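\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{maxlemma}[equation]{Maximal Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\Prob}{\mathbb{P}}
\newcommand*{\dif}{\mathrm{d}}
\newcommand*{\inv}{^{-1}}
\newcommand*{\Jump}{\mathcal{N}}
\newcommand*{\Res}{\mathcal{R}}
\newcommand*{\Loss}{\mathcal{L}}
\newcommand*{\Dict}{\mathcal{D}}
\newcommand*{\Hil}{\mathcal{H}}
\newcommand*{\Gram}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
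\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Jumps of double ergodic averages on nilpotent groups]{The endpoint jump inequality for double ergodic averages on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double ergodic averages of two $\Z^d$-actions generating a nilpotent group make, on average, $O(\epsilon^{-2})$ pointwise jumps of size $\epsilon$.
This is the bound that holds for martingales, and it is optimal.
It implies $r$-variational estimates for all $r>2$ and almost everywhere convergence in the nilpotent Roth theorem of Bergelson and Leibman.
\end{abstract}
\maketitle

\section{Introduction}
Bergelson and Leibman discovered that the ergodic Roth theorem does not depend on commutativity.
\begin{theorem*}[{\cite{BL02}}]
Let $T,S$ be invertible measure-preserving transformations of a probability space $(X,\mu)$ that generate a nilpotent group.
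Then for all $f,g\in L^\infty(X)$ the averages
\[
\frac1N\sum_{n=1}^N f(T^n\xi)\,g(S^n\xi)
\]
converge in $L^2(X)$.
\end{theorem*}
Walsh \cite{Wal12} extended this to any number of functions and to polynomial iterates, and Zorin-Kranich \cite{ZK16} to averages over amenable groups.
Almost everywhere convergence of nilpotent polynomial averages is the Furstenberg--Bergelson--Leibman conjecture \cite[\S5.5]{BL02}, surveyed in \cite{Mir26}.
For commuting transformations, cases of it are due to Bourgain \cite{Bou89,Bou90}, Krause, Mirek, and Tao \cite{KMT22}, Kosz, Mirek, Peluse, Wan, and Wright \cite{KMPWW}, and OpenAI \cite{OAImix}.
For non-commuting transformations and one function, see \cite{IMMS23} for step two and \cite{Step26a,Step26b} for arbitrary step.

The arguments in \cite{Wal12,ZK16} give uniform but very large bounds on the rate of metastability in norm.
Our aim is to show that, for two functions and linear iterates, the averages in fact oscillate no more than a martingale does, and that this is true pointwise.

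The following notation is in force throughout.
We fix integers $d,s\ge1$ and two measure-preserving actions $(T^n)_{n\in\Z^d}$ and $(S^n)_{n\in\Z^d}$ on a probability space $(X,\mu)$ that together generate a nilpotent group of step at most $s$.
We write
\[
A_N(f,g)(\xi)=N^{-d}\sum_{n\in\{0,\dots,N-1\}^d}f(T^n\xi)\,g(S^n\xi).
\]
For a sequence $y$ in a normed space, the \emph{jump count} $\Jump_\epsilon(y)$ is the supremum of all $m$ for which there are indices $p_1<q_1\le p_2<\dots\le p_m<q_m$ with $\|y_{q_i}-y_{p_i}\|>\epsilon$ for all $i$.
The \emph{$r$-variation} $V^r(y)$ is the supremum of $(\sum_i\|y_{p_{i+1}}-y_{p_i}\|^r)^{1/r}$ over increasing sequences of indices.
The positive constants $c$, $C$, and those implicit in $\lesssim$ depend only on $d$ and $s$ unless indicated otherwise.

\begin{theorem}\label{thm:main}
For all $f,g\in L^\infty(X)$ and all $\epsilon>0$ we have
\[
\int_X\Jump_\epsilon\big((A_N(f,g)(\xi))_{N\ge1}\big)\,\dif\mu(\xi)\lesssim\epsilon^{-2}\|f\|_\infty^2\|g\|_\infty^2.
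\]
\end{theorem}
\begin{corollary}\label{cor:main}
For every $r>2$ we have $\|V^r(A_N(f,g))\|_{L^r(X)}\lesssim_r\|f\|_\infty\|g\|_\infty$.
If $f\in L^p(X)$ and $g\in L^q(X)$ with $1/p+1/q\le1$, then $A_N(f,g)$ converges almost everywhere.
\end{corollary}

For $g\equiv1$ Theorem~\ref{thm:main} is the classical jump inequality for bounded functions \cite{Bou89,JKRW98}, and already there the exponent $2$ cannot be lowered, cf.\ \cite{JW04}.
For powers of a single transformation, variational estimates were proved by Do, Oberlin, and Palsson \cite{DOP17} and, in the range $r>2$, by Becker and Durcik \cite{BD26}.
For commuting transformations, norm-variation estimates are due to Durcik, Kova\v c, \v Skreb, and Thiele \cite{DKST19}, see also \cite{DDRST26}.
The closest pointwise result is the $r$-variational estimate, $r>2$, for the triangular Hilbert transform \cite{OAItht}.
It concerns the real-variable counterpart of two commuting transformations and loses a logarithm at the endpoint.
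To our knowledge the endpoint in Theorem~\ref{thm:main} is new even when $T$ and $S$ commute.

Splitting $n$ into residue classes extends the convergence statement to virtually nilpotent groups.
Among finitely generated solvable groups nothing more is possible, since in the presence of exponential growth even norm convergence can fail \cite{BL04}.
On the other hand, our argument is bilinear in an essential way.
It does not treat three or more functions or nonlinear iterates, so it does not settle the full conjecture.

The idea is to approximate the restrictions of $f$ and $g$ to orbits by regularized least squares (ridge regression \cite{HK70}), using nearby orbits as regressors.
A double average then becomes a series of inner products $\ip vw$, where the coefficient vector $v$ behaves like a martingale along $T$ and $w$ behaves like a martingale along $S$.
Nilpotency is used to show that $v$ and $w$ are rarely aligned, which makes the series converge.
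The expansion is modelled on the splitting by the size of Fourier coefficients in \cite{Bou90}, and the choice of regressors is an energy increment argument as in \cite{Wal12}.
Energies of Gram matrices also drive the different proofs in \cite{DKST19,OAItht}, and high powers of an averaging operator on a nilpotent group are central in \cite{IMMS23}.
We start with the martingale case, presented as a statement about least squares.

\section{Jumps of martingales}\label{sec:martingale}
Directly from the definition, for sequences in a Hilbert space we have
\begin{equation}\label{eq:subadd}
\Jump_\epsilon\Big(\sum_\ell y^\ell\Big)\le\sum_\ell\Jump_{\epsilon_\ell}(y^\ell)\ \text{ if }\sum_\ell\epsilon_\ell\le\epsilon,
\qquad
\epsilon^2\Jump_\epsilon(y)\le4\sum_j\|y_j\|^2.
\end{equation}
Our sequences will be indexed by \emph{scales} $0\le j\le J+1$, with time running from large scales to small ones.
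Suppose that $y_{J+1}=0$.
The \emph{$\epsilon$-skeleton} $\bar y$ is defined downwards, starting with $\bar y_{J+1}=0$.
If $\|y_j-\bar y_{j+1}\|>\epsilon$, we call $j$ a \emph{stop} and set $\bar y_j=y_j$; otherwise we set $\bar y_j=\bar y_{j+1}$.
Then
\begin{equation}\label{eq:stops}
\|y_j-\bar y_j\|\le\epsilon,\qquad \Jump_{2\epsilon}(y)\le\#\{\text{stops}\}\le\Jump_\epsilon(y).
\end{equation}

Consider a countable set with partitions $\mathcal P_0,\dots,\mathcal P_{J+1}$ into finite \emph{atoms}, where $\mathcal P_0$ consists of singletons and $\mathcal P_j$ refines $\mathcal P_{j+1}$.
A sequence of functions $(v_j)$ is \emph{adapted} if $v_j$ is constant on each $\sigma\in\mathcal P_j$; this value is denoted by $v(\sigma)$.
We write $\E_\sigma$ for the average over $\sigma$.
A nonnegative adapted sequence $\gamma$ is \emph{$K$-Carleson} if $\E_\sigma\sum_{i\le j}\gamma_i\le K$ for all $j$ and all $\sigma\in\mathcal P_j$.
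In this case every nonnegative adapted sequence $\rho$ satisfies the Carleson embedding inequality
\begin{equation}\label{eq:carleson}
\sum_x\sum_j\rho_j(x)\gamma_j(x)\le K\sum_x\max_j\rho_j(x).
\end{equation}
To see this, apply the Carleson condition to the maximal atoms with $\rho(\sigma)>t$ and integrate over $t>0$.

\begin{lemma}\label{lem:least-squares}
Let $v$ be adapted with values in the unit ball of a Hilbert space and $v_{J+1}=0$.
Suppose that there is an adapted sequence $\Res$ with values in $[0,1]$ such that, whenever an atom $\sigma$ is partitioned into atoms $\sigma'$ of arbitrary smaller scales,
\begin{equation}\label{eq:pyth}
\sum_{\sigma'}|\sigma'|\,\|v(\sigma')-v(\sigma)\|^2\le|\sigma|\Res(\sigma)-\sum_{\sigma'}|\sigma'|\Res(\sigma').
\end{equation}
Then for every $\epsilon$-skeleton the sequence $\|\bar v_j-\bar v_{j+1}\|^2$ is $5$-Carleson.
\end{lemma}
\begin{proof}
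Call $\sigma\in\mathcal P_j$ stopping if $j$ is a stop on $\sigma$.
Partition a stopping atom $\sigma$ of positive scale into the maximal stopping atoms of smaller scale and the remaining singletons, and apply \eqref{eq:pyth}.
Iterating, we see that the squared increments of $\bar v$ at scales below that of $\sigma$ have total mass at most $|\sigma|\Res(\sigma)\le|\sigma|$ on $\sigma$.
The increment at the scale of $\sigma$ adds at most $4|\sigma|$.
Now sum over the maximal stopping atoms inside a given atom.
\end{proof}

If $|F|\le1$ and $F$ has mean zero on the largest atoms, then the martingale $v(\sigma)=\E_\sigma F$ minimizes $\E_\sigma|F-v|^2$, and \eqref{eq:pyth} holds with $\Res(\sigma)$ the minimal value.
Each stop contributes at least $\epsilon^2$ in the lemma, so by \eqref{eq:stops} the average of $\Jump_{2\epsilon}(v)$ is at most $5\epsilon^{-2}$.
This is the standard proof of the martingale jump inequality, see \cite{Bou89}.
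What matters for us is that it survives if the constant $v$ is replaced by a linear combination of regressors, and if more regressors become available at smaller scales.

\section{Tiles and cells}\label{sec:tiles}
Let $\Gamma$ be the largest quotient of the free product $\Z^d*\Z^d$ that is nilpotent of step at most $s$, and let $\Gamma=\Gamma_1\ge\Gamma_2\ge\cdots$ be its lower central series.
The elements of the two factors are written $a^n$ and $b^n$, $n\in\Z^d$.
The \emph{generators} are the $2d$ elements $a^n,b^n$ with $n$ a standard basis vector.
Let $\dist(x,y)$ be the word length of $xy\inv$, and let $B(x,r)$ denote closed balls.
By the Bass--Guivarc'h formula \cite{Bas72,Gui73},
\[
r^D\lesssim|B(x,r)|\lesssim r^D\quad(r\ge1),\qquad D=\sum_{i=1}^s i\rank(\Gamma_i/\Gamma_{i+1}).
\]
Let $u\colon\Gamma\to\Z^d$ be the homomorphism with $u(a^n)=u(b^n)=n$.

Until the final proof we fix $\beta\in\Z^d$, an integer $J\ge1$, a radius $R\ge2^J$, and functions $f,g\colon\Gamma\to[-1,1]$ supported in $B(1,R)$.
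The \emph{cubes of scale $j$} are the sets $\beta+2^jm+\{0,\dots,2^j-1\}^d$, $m\in\Z^d$.
We write $I_j(x)$ for the one that contains $u(x)$.
A subcube of scale $j-k$ of a cube of scale $j$ is said to have \emph{depth} $k$.
We put $\ip\phi\psi_I=\E_I(\phi\psi)$ and $\|\phi\|_I^2=\ip\phi\phi_I$.

\begin{definition}
The \emph{$a$-tile} of scale $j$ through $x\in\Gamma$ is
\[
\sigma=\{a^nx:u(x)+n\in I_j(x)\}.
\]
Its cube is $I_\sigma=I_j(x)$, and its \emph{profile} is the function $\phi_\sigma(t)=f(a^{t-u(x)}x)$ on $\Z^d$.
The \emph{$b$-tiles} and their profiles are defined in the same way, using $b$ and $g$.
\end{definition}
A tile remembers its type and its scale.
It has $2^{jd}$ elements and diameter at most $d2^j$, and its profile does not depend on the choice of $x\in\sigma$.
The tiles of each type form a sequence of partitions as in \S\ref{sec:martingale}.
The \emph{parent} $\hat\sigma$ is the tile of the same type and scale $j+1$ that contains $\sigma$; it has the same profile.
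Tiles of scale at most $J+1$ that meet $B(1,R)$ lie in $\Omega:=B(1,(2d+1)R)$.
If $\sigma,\tau$ are the $a$-tile and the $b$-tile of some scale through $x$, then for every cube $I$ we set
\[
M_I(x):=\ip{\phi_\sigma}{\phi_\tau}_I=\E_{t\in I}f(a^{t-u(x)}x)\,g(b^{t-u(x)}x).
\]
These dyadic averages are our main object.

For each $0\le j\le J$ choose a maximal $2^j$-separated subset of $\Gamma$ and assign every point of $\Gamma$ to a nearest element of it.
Cut the resulting classes by the sets $u\inv(I)$, where $I$ runs over the cubes of scale $j$.
The nonempty pieces are the \emph{cells} of scale $j$.
We write $j(Q)$ for the scale of a cell $Q$ and $I_Q$ for its cube.
Cells of different scales need not be nested.
A cell of scale $j$ has diameter at most $2^{j+1}$, and a ball of radius $K2^j$ meets $O_K(1)$ cells of scale $j$.
When we say that a tile meets a cell, both are understood to have the same scale, so that $I_\sigma=I_Q$.
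Every tile meets $O(1)$ cells, and every cell of scale $j$ meets $O(\nu_j)$ tiles, where
\[
\nu_j:=2^{j(D-d)}.
\]

\section{Smoothing}\label{sec:smoothing}
In this section we show that a bounded number of long steps along $a$ and $b$ suffices to spread out over a ball.
Apart from polynomial growth, this is the only property of $\Gamma$ that we need.

Fix an integer $N\ge1$.
Let $h_1,h_2,\dots$ be independent, each distributed as the difference of two independent uniform elements of $\{p\in\Z:|p|<N\}$, and put
\[
W_i(t)=|\E\,e(th_1\cdots h_i)|,\qquad e(t)=e^{2\pi\sqrt{-1}\,t}.
\]
\begin{lemma}\label{lem:weyl}
For every $i\ge1$ there is a positive integer $p=p(i)$ with $\int_0^1W_i(t)^p\,\dif t\lesssim_iN^{-i}$.
\end{lemma}
\begin{proof}
By induction on $i$ we find $p$ and a random integer $Y$ such that
\[
|Y|\lesssim_iN^i,\qquad\max_n\Prob(Y=n)\lesssim_iN^{-i},\qquad W_i(t)^p\le\E\,e(tY).
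\]
The lemma follows on integrating in $t$.
For $i=1$ take $p=1$ and $Y=h_1$.
Given $p$ and $Y$ for $i$, let $q=i+2$ and $Y'=h_1Y_1+\dots+h_qY_q$, where the $Y_m$ are copies of $Y$, independent of each other and of the $h_m$.
Jensen's inequality gives
\[
W_{i+1}(t)^{pq}\le\big(\E\,W_i(th_1)^p\big)^q\le\big(\E\,e(th_1Y_1)\big)^q=\E\,e(tY').
\]
Condition on $h=(h_1,\dots,h_q)\neq0$, say with $|h_1|=|h|_\infty$.
Each $Y_m$ lies in a given residue class modulo $h_1$ with probability $O_i(1/|h_1|)$.
Hence $\sum_{m\ge2}h_mY_m\equiv n\pmod{h_1}$ with probability $O_i(\gcd(h)/|h|_\infty)$.
Given $Y_2,\dots,Y_q$, at most one value of $Y_1$ makes $Y'=n$.
Sorting the vectors $h$ by $m=\gcd(h)$, we obtain
\[
\Prob(Y'=n)\lesssim_iN^{-q}+N^{-i-q}\sum_{m\le2N}\ \sum_{0<|h'|_\infty\le2N/m}\frac1{|h'|_\infty}
\lesssim_iN^{-q}+N^{-i-q}\sum_{m\ge1}\Big(\frac Nm\Big)^{q-1},
\]
which is $O_i(N^{-i-1})$.
\end{proof}

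Let $\lambda$ be the law of $b^{n_1}a^{n_2}a^{n_3}b^{n_4}$, where the $n_i$ are independent and uniform in $\{n\in\Z^d:|n|_\infty<N\}$.
In every unitary representation $\pi$ the operator $\pi(\lambda)$ has the form $\mathsf{BAAB}$ with self-adjoint contractions $\mathsf A,\mathsf B$, so it is positive.

\begin{lemma}\label{lem:local-limit}
There is $n_0=n_0(d,s)\ge1$ such that $\max_x\lambda^{*n_0}(x)\lesssim N^{-D}$.
\end{lemma}
\begin{proof}
Since $\lambda^{*n_0}$ is positive definite, it suffices to consider $x=1$.
We prove the bound for the groups $\Gamma/\Gamma_{i+1}$, each with its own growth exponent, by induction on $i$.
The case $i=0$ is trivial, and to keep the notation we write out the step $i=s$.
Let $Z=\Gamma_s$ and $\varrho=\rank Z$.
The induction hypothesis says that $\lambda^{*n_1}(Z)\lesssim N^{-D+s\varrho}$ for some $n_1$.

For a character $\chi$ of the central subgroup $Z$ let $\pi_\chi$ be the induced representation of $\Gamma$.
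In it $Z$ acts by $\chi$, and there is a unit vector $\delta$ with $\ip{\pi_\chi(x)\delta}\delta=\chi(x)1_Z(x)$.
By positivity, for every $n_2$ we have
\begin{equation}\label{eq:central}
\lambda^{*(n_1+n_2)}(1)=\int_{\hat Z}\ip{\pi_\chi(\lambda)^{n_1+n_2}\delta}\delta\,\dif\chi\le\lambda^{*n_1}(Z)\int_{\hat Z}\|\pi_\chi(\lambda)\|^{n_2}\,\dif\chi.
\end{equation}
Let $g_1,\dots,g_s$ be generators, and put $z_1=g_1$ and $z_i=[g_i,z_{i-1}]$, where $[x,y]=xyx\inv y\inv$.
We claim that
\begin{equation}\label{eq:nil-weyl}
\|\pi_\chi(\lambda)\|^{s2^s}\le W_s(t)\quad\text{if }\chi(z_s)=e(t).
\end{equation}
Write $\pi=\pi_\chi$.
We have $\|\pi(\lambda)\|^s=\|\pi(\lambda^{*s})\|$, and $\lambda^{*s}$ is the law of a product of $s$ blocks, each containing a power of every generator, with all exponents independent.
Freeze all exponents except one exponent $p_i$ of $g_i$ in the $i$-th block from the right, and move the frozen factors to the left.
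By the triangle inequality there are conjugates $\tilde g_i$ of $g_i$ such that
\[
\|\pi(\lambda)\|^s\le\|\E\,\pi(P_1)\|,\qquad\text{where }P_i=\tilde g_s^{\,p_s}\cdots\tilde g_i^{\,p_i},\quad P_{s+1}=1.
\]
Let $U_0=P_1$, and let $U_i=U_{i-1}(U_{i-1}')\inv$, where the prime means that $p_i$ is replaced by an independent copy $p_i'$.
The operator inequality $(\E V)(\E V)^*\le\E VV^*$, applied to $V=\E_{p_i}\pi(U_{i-1})$, gives $\|\E\,\pi(U_{i-1})\|^2\le\|\E\,\pi(U_i)\|$.
By induction $U_i=P_{i+1}c_iP_{i+1}\inv$, where
\[
c_1=\tilde g_1^{\,p_1-p_1'},\qquad c_i=[\tilde g_i^{\,p_i},c_{i-1}]\,[\tilde g_i^{\,p_i'},c_{i-1}]\inv.
\]
Commutators are bilinear on the lower central quotients, so $c_i\equiv z_i^{h_1\cdots h_i}$ modulo $\Gamma_{i+1}$, with $h_i=p_i-p_i'$.
Thus $U_s=z_s^{h_1\cdots h_s}$, and \eqref{eq:nil-weyl} follows.

The elements $z_s$ obtained in this way generate $Z$, so we can choose $\varrho$ of them that are linearly independent.
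For Haar distributed $\chi$ the values of $\chi$ at these elements are independent and uniform on the circle.
Take $n_2=s2^s\varrho\,p(s)$.
By \eqref{eq:nil-weyl} and Lemma~\ref{lem:weyl} the last integral in \eqref{eq:central} is $O(N^{-s\varrho})$.
\end{proof}

A function $w$ from $\Gamma$ to a real Hilbert space is called \emph{$\theta$-diffuse at scale $j$} if
\[
\sum_{y\in B(x,2^j)}\ip z{w(y)}^2\le\theta\,2^{jD}\|z\|^2\quad\text{for all }x\in\Gamma\text{ and all vectors }z.
\]
\begin{proposition}\label{prop:smoothing}
Put $\kappa=1/(2n_0)$, and let $B$ be a ball of radius $K2^j$.
\begin{enumerate}
\item\label{it:vectors}
Let $v$ be constant on $a$-tiles and $w$ on $b$-tiles of scale $j$, with $\|v\|,\|w\|\le1$.
If $w$ is $\theta$-diffuse at scale $j$, then $\sum_{x\in B}\ip{v(x)}{w(x)}^2\lesssim_K\theta^\kappa2^{jD}$.
\item\label{it:sets}
Let $V$ be a union of $a$-tiles and $W$ a union of $b$-tiles of scale $j$.
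If each of them has at most $\eta2^{jD}$ points in every ball of radius $2^j$, then $|V\cap W\cap B|\lesssim_K\eta^{1+\kappa}2^{jD}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $P_a,P_b$ be the averaging projections onto the functions that are constant on $a$-tiles, respectively $b$-tiles, of scale $j$.
The positive operator $L=P_bP_aP_aP_b$ has a nonnegative kernel that is at most $2^{4d}\lambda(yx\inv)$, where $N=2^j$.
By Lemma~\ref{lem:local-limit} the kernel of $L^{n_0}$ is $O(2^{-jD})$, and it vanishes for $\dist(x,y)>C2^j$.
Let $F=P_aF$ and $G=P_bG$ be finitely supported and Hilbert space valued.
Then $\ip FG^2\le\|F\|_2^2\ip{LG}G$, and Jensen's inequality for the spectral measure of $L$ yields
\begin{equation}\label{eq:smoothing}
|\ip FG|\lesssim\|F\|_2\|G\|_2^{1-2\kappa}\Big(2^{-jD}\sum_{\dist(x,y)\le C2^j}|\ip{G(x)}{G(y)}|\Big)^\kappa.
\end{equation}
For \eqref{it:vectors} let $F$ and $G$ be the restrictions of $v\otimes v$ and $w\otimes w$ to the tiles of the respective type that meet $B$.
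Then $\|F\|_2^2,\|G\|_2^2\lesssim_K2^{jD}$, and the bracket is $O_K(\theta2^{jD})$.
For \eqref{it:sets} restrict $1_V$ and $1_W$ in the same way.
Then $\|F\|_2^2,\|G\|_2^2\lesssim_K\eta2^{jD}$, and the bracket is $O_K(\eta^22^{jD})$.
\end{proof}

\section{Regression coefficients}\label{sec:regression}
A cell $Q'$ of scale $j+1$ is a \emph{predecessor} of a cell $Q$ of scale $j$ if $\dist(Q,Q')\le d2^{j+1}$.
Let $\Dict(Q)$ be the finite set consisting of $Q$, its predecessors, their predecessors, and so on.
Summing a geometric series we see that
\begin{equation}\label{eq:local}
\dist(Q,Q')\lesssim2^{j(Q')}\quad\text{for }Q'\in\Dict(Q).
\end{equation}
The definition is designed so that
\begin{equation}\label{eq:nested}
\Dict(Q')\subset\Dict(Q)\setminus\{Q\}\quad\text{if $Q$ meets a tile $\sigma$ and $Q'$ meets $\hat\sigma$.}
\end{equation}
This monotonicity spares us all error terms from tiles that cross the boundary of a cell.

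Let $\Hil$ be the real $\ell^2$ space on the set of pairs $(Q,\sigma)$, where $\sigma$ is a tile of either type that meets the cell $Q$.
Let $\Hil_Q$ be the subspace spanned by the pairs whose cell belongs to $\Dict(Q)$.
A \emph{weight} is a function $\omega$ from the set of cells to $[0,\infty)$.
For finitely supported $c\in\Hil$, a function $\phi\colon\Z^d\to\R$, and a cube $I$ put
\[
Fc=\sum_{(Q,\sigma)}\Big(\frac{\omega(Q)}{\nu_{j(Q)}}\Big)^{1/2}c_{Q,\sigma}\,\phi_\sigma,
\qquad
\Loss_I(\phi,c)=\|\phi-Fc\|_I^2+\|c\|^2.
\]
\begin{definition}
The \emph{coefficient vector} $c_\omega(\phi;Q,I)$ is the minimizer of $\Loss_I(\phi,\cdot)$ on $\Hil_Q$, and the \emph{residual} $\Res_\omega(\phi;Q,I)$ is the minimal value.
\end{definition}
We omit $\omega$ when it is fixed.
Regarding $F$ as an operator from $\Hil_Q$ to $L^2(I)$, we have
\begin{equation}\label{eq:resolvent}
c(\phi;Q,I)=F^*(1+FF^*)\inv\phi,\qquad\Res(\phi;Q,I)=\ip\phi{(1+FF^*)\inv\phi}_I.
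\end{equation}
In particular, $c$ is linear and $\Res$ is a quadratic form in $\phi$.
The residual decreases when $\omega$ or $\Dict(Q)$ increases, and
\begin{gather}
\|c(\phi;Q,I)\|^2\le\Res(\phi;Q,I)\le\|\phi\|_I^2,\label{eq:trivial}\\
\|c'-c(\phi;Q,I)\|^2\le\Loss_I(\phi,c')-\Res(\phi;Q,I)\quad\text{for all }c'\in\Hil_Q.\label{eq:convex}
\end{gather}
If a cube $I$ is partitioned into cubes $I'$, then $\Loss_I$ is the average of the $\Loss_{I'}$ with weights $|I'|/|I|$.

\subsection{Processes}
An \emph{$a$-process} is a sequence $(v_j)_{0\le j\le J+1}$, adapted to the $a$-tiles, with values in the unit ball of $\Hil$, that vanishes outside $\Omega$ and has $v_{J+1}=0$.
We define $b$-processes likewise.

For every tile $\sigma$ of scale at most $J$ fix a cell $Q_\sigma$ that meets it.
Given a weight, the \emph{basic process} of either type and its residual are
\[
v(\sigma)=c(\phi_\sigma;Q_\sigma,I_\sigma),\qquad\Res(\sigma)=\Res(\phi_\sigma;Q_\sigma,I_\sigma).
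\]
At scale $J+1$ we put $v(\sigma)=0$ and $\Res(\sigma)=\|\phi_\sigma\|_{I_\sigma}^2$, and we put $\Res_i=0$ for $i<0$.
For $k\ge1$ and a tile $\sigma$ of scale $j\le J$ let
\[
\gamma^k(\sigma)=\Loss_{I_\sigma}(\phi_\sigma,v(\hat\sigma))-\E_\sigma\Res_{j-k}.
\]
\begin{lemma}\label{lem:energy}
For every weight the following hold.
\begin{enumerate}
\item\label{it:pyth}
The basic process satisfies \eqref{eq:pyth}.
\item\label{it:carl}
The sequence $\gamma^k$ is nonnegative, $O(k)$-Carleson, and supported in $\Omega$.
\item\label{it:sub}
If $\sigma$ has scale $j\ge k$, then
\[
\E_{I'}\max_Q\|c(\phi_\sigma;Q,I')-v(\hat\sigma)\|^2\le\gamma^k(\sigma),
\]
where $I'$ runs over the subcubes of $I_\sigma$ of depth $k$ and $Q$ over the cells that meet $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\sigma'\subset\sigma$ has smaller scale, then $v(\sigma)\in\Hil_{Q_{\sigma'}}$ by \eqref{eq:nested}.
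So \eqref{eq:convex} gives $\|v(\sigma')-v(\sigma)\|^2\le\Loss_{I_{\sigma'}}(\phi_\sigma,v(\sigma))-\Res(\sigma')$.
Summing over a partition of $\sigma$ proves \eqref{it:pyth}.

In \eqref{it:sub} let $\sigma'\subset\sigma$ be the tile with cube $I'$.
By \eqref{eq:nested} we have $v(\hat\sigma)\in\Hil_Q\subset\Hil_{Q_{\sigma'}}$, so
\[
\|c(\phi_\sigma;Q,I')-v(\hat\sigma)\|^2\le\Loss_{I'}(\phi_\sigma,v(\hat\sigma))-\Res(\phi_\sigma;Q,I')\le\Loss_{I'}(\phi_\sigma,v(\hat\sigma))-\Res(\sigma').
\]
Averaging over $I'$ proves \eqref{it:sub}, and also the nonnegativity of $\gamma^k$, which is clear for $j<k$.
Finally, for a tile $\sigma$ of scale $j$ we have $\gamma^k(\sigma)\le2^d\Res(\hat\sigma)\le2^d$ and
\[
\E_\sigma\sum_{i<j}\gamma_i^k=\sum_{i<j}\E_\sigma(\Res_{i+1}-\Res_{i-k})\le k+1.
\]
If $\hat\sigma$ does not meet $B(1,R)$, then $\Res(\hat\sigma)=0$ and hence $\gamma^k(\sigma)=0$.
\end{proof}

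A \emph{process of depth $k\ge1$} is obtained by choosing, for each tile $\sigma$ of a given type and of scale $k\le j\le J$, a cell $Q$ that meets $\sigma$ and a subcube $I'\subset I_\sigma$ of depth $k$.
Its value on $\sigma$ is $c(\phi_\sigma;Q,I')$, and it vanishes at all other scales.
The basic process is said to have depth $0$.

\begin{lemma}\label{lem:process-jumps}
Every process $w$ of depth $k\ge0$ satisfies $\sum_x\Jump_\epsilon(w(x))\lesssim2^{Ck}\epsilon^{-2}R^D$ for all $\epsilon>0$.
\end{lemma}
\begin{proof}
For the basic process $v$ this follows from Lemmas \ref{lem:least-squares} and \ref{lem:energy} together with \eqref{eq:stops}.
For $k\ge1$ and $k\le j\le J$ we have $\|w_j-v_{j+1}\|^2\le2^{kd}\gamma_j^k$, so \eqref{eq:subadd} handles the jumps within this range of scales.
There are at most two other jumps, and they occur only if $x\in\Omega$ and $\epsilon<2$.
\end{proof}

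\subsection{The choice of the weight}
We now find a weight of bounded total mass whose large multiples leave diffuse residuals.
For a cell $Q$ and a weight $\omega$ consider the quadratic form
\[
\Gram_{\omega,Q}(\zeta)=\Res_\omega\Big(\sum_\sigma\zeta_\sigma\phi_\sigma;Q,I_Q\Big),
\]
where $\sigma$ runs over the tiles of both types that meet $Q$.
Its operator norm is denoted by $\|\Gram_{\omega,Q}\|$.

\begin{proposition}\label{prop:weight}
There is a weight $\alpha$ such that
\begin{equation}\label{eq:mass}
\sum_Q\alpha(Q)2^{j(Q)D}\lesssim R^D,
\end{equation}
and $\|\Gram_{2^\ell\alpha,Q}\|\lesssim2^{-\ell/3}\nu_{j(Q)}$ for all integers $\ell\ge0$ and all cells $Q$.
\end{proposition}
\begin{proof}
For each $m\ge0$ we construct a weight $\omega=2^m\alpha_m$, with $\alpha_m$ taking the values $0$ and $1$, by downward induction on the scale.
Let $Q$ have scale $j$, so that $\omega$ is already defined on $\Dict(Q)\setminus\{Q\}$.
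Let $\Gram^-$ and $\Gram^+$ be the forms $\Gram_{\omega,Q}$ that result from $\alpha_m(Q)=0$ and $\alpha_m(Q)=1$, respectively.
Then $\Gram^+\le\Gram^-$.
Moreover $\|\Gram^+\|\le2^{-m}\nu_j$, since $\sum\zeta_\sigma\phi_\sigma$ is represented exactly by $c_{Q,\sigma}=(2^{-m}\nu_j)^{1/2}\zeta_\sigma$.
We set $\alpha_m(Q)=1$ if and only if $\|\Gram^-\|>2^{1-m}\nu_j$.
In either case
\begin{equation}\label{eq:gram}
\|\Gram_{\omega,Q}\|\le2^{1-m}\nu_j.
\end{equation}

Suppose that $\alpha_m(Q)=1$.
Then $\tr(\Gram^--\Gram^+)\ge\|\Gram^-\|-\|\Gram^+\|\ge2^{-m}\nu_j$.
Consider the basic processes for the completed weight $\omega$.
By \eqref{eq:nested} the diagonal entry of $\Gram^-$ at $\sigma$ is at most $\Loss_{I_\sigma}(\phi_\sigma,v(\hat\sigma))$, and that of $\Gram^+$ is at least $\E_\sigma\Res_{j-1}$.
Multiplying by $|\sigma|=2^{jd}$, we obtain
\[
2^{-m}2^{jD}\le\sum_{\sigma\text{ meets }Q}|\sigma|\,\gamma^1(\sigma).
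\]
Each tile meets $O(1)$ cells, so Lemma~\ref{lem:energy}\eqref{it:carl} gives $\sum_Q\alpha_m(Q)2^{j(Q)D}\lesssim2^mR^D$.
Therefore $\alpha=\sum_m4^{-m}\alpha_m$ satisfies \eqref{eq:mass}.
Since $2^\ell\alpha\ge2^m\alpha_m$ for $m=\lfloor\ell/3\rfloor$, the second claim follows from \eqref{eq:gram}.
\end{proof}

From now on $\alpha$ is this weight, and we write $c^\ell=c_{2^\ell\alpha}$ for $\ell\in\Z$.
\begin{lemma}\label{lem:expansion}
Let $\sigma$, $\tau$, and $Q$ be the $a$-tile, the $b$-tile, and the cell of scale $j\le J$ through $x$.
For every cube $I\subset I_j(x)$ we have
\[
M_I(x)=2^{-1/2}\sum_{\ell\in\Z}\ip{c^\ell(\phi_\sigma;Q,I)}{c^{\ell+1}(\phi_\tau;Q,I)}.
\]
\end{lemma}
\begin{proof}
Let $F\colon\Hil_Q\to L^2(I)$ correspond to the weight $\alpha$, and put $G_\ell=(1+2^\ell FF^*)\inv$.
Then $G_\ell-G_{\ell+1}=2^\ell G_\ell FF^*G_{\ell+1}$ and $c^\ell(\phi;Q,I)=2^{\ell/2}F^*G_\ell\phi$.
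Hence the $\ell$-th term, including the factor $2^{-1/2}$, equals $\ip{\phi_\sigma}{(G_\ell-G_{\ell+1})\phi_\tau}_I$.
As $\ell\to-\infty$ we have $G_\ell\to1$.
As $\ell\to\infty$ we have $\ip{\phi_\sigma}{G_\ell\phi_\tau}_I\to0$ by the Cauchy--Schwarz inequality, \eqref{eq:resolvent}, and Proposition~\ref{prop:weight}, because $\Loss_I\le(|I_Q|/|I|)\Loss_{I_Q}$.
\end{proof}

\section{The maximal lemma}\label{sec:maximal}
For a $b$-process $w$ and an $a$-tile $\sigma$ of scale $j$ define the \emph{alignment}
\[
\rho^w(\sigma)=\max_{\|z\|\le1}\E_{x\in\sigma}\ip z{w_j(x)}^2\in[0,1].
\]
This is a sequence adapted to the $a$-tiles and supported in $B(1,CR)$.
The alignment of an $a$-process along $b$-tiles is defined symmetrically, and the results below hold with $a$ and $b$ interchanged.

Proposition~\ref{prop:smoothing} shows that a diffuse process has small alignment at any one scale.
The next result controls all scales at once.
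Its proof selects a moderate number of places and scales at which it is enough to check.

\begin{maxlemma}\label{lem:maximal}
Let $w$ be a $b$-process such that $w_j$ is $\theta$-diffuse at scale $j$ for every $j$.
Suppose that $U\ge1$ and $\sum_x\Jump_\epsilon(w(x))\le U\epsilon^{-2}R^D$ for all $\epsilon>0$.
Then
\[
\sum_x\max_j\rho^w_j(x)\lesssim U\theta^cR^D.
\]
\end{maxlemma}
\begin{proof}
We may assume that $\theta<1$.
Let $\epsilon,\eta\in(0,1)$ be chosen later.
Let $E$ be the union of the maximal $a$-tiles with $\rho^w(\sigma)>9\epsilon^2$.
On each such tile let $\tau(x)$ be its scale and $z(x)$ a unit vector that attains the maximum in the definition of $\rho^w(\sigma)$.
Then $|E|\lesssim R^D$ and
\begin{equation}\label{eq:lower}
9\epsilon^2|E|\le\sum_{x\in E}\ip{z(x)}{w_{\tau(x)}(x)}^2.
\end{equation}
The function $z_i$ that equals $z$ on $\{x\in E:\tau(x)\ge i\}$ and vanishes elsewhere is constant on $a$-tiles of scale $i$.
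Stops will refer to the $\epsilon$-skeleton of $w$.

We define sets $V_j$, $W_j$ and \emph{flagged} cells by downward induction, starting with $V_{J+1}=W_{J+1}=\emptyset$.
The sets
\[
V_j'=V_{j+1}\cup\{x\in E:\tau(x)=j\},\qquad W_j'=W_{j+1}\cup\{x:j\text{ is a stop of }w(x)\}
\]
are unions of $a$-tiles and of $b$-tiles of scale $j$, respectively.
Flag every cell of scale $j$ that meets more than $\eta\nu_j$ of these tiles.
Obtain $V_j$ and $W_j$ from $V_j'$ and $W_j'$ by removing the tiles that meet a flagged cell.

By construction, $V_j$ and $W_j$ have $O(\eta2^{jD})$ points in every ball of radius $2^j$.
A point is removed from the sets $V_j'$ at most once, and from the sets $W_j'$ at most once per stop.
The tiles removed because of a flagged cell of scale $j$ have total size at least $\eta2^{jD}$, and each tile meets $O(1)$ cells.
Hence
\begin{equation}\label{eq:packing}
\sum_{Q\text{ flagged}}2^{j(Q)D}\lesssim\eta\inv\Big(|E|+\sum_x\Jump_\epsilon(w(x))\Big)\lesssim\eta\inv U\epsilon^{-2}R^D.
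\end{equation}

Let $x\in E$.
Let $j\le\tau(x)$ be the largest scale at which one of the two tiles through $x$ meets a flagged cell $Q$.
Such a scale exists: otherwise $x\in V_0'$, and then the cell of scale $0$ through $x$ is flagged because $\eta\nu_0<1$.
Put $i=\min(j+1,\tau(x))$.
If $i<\tau(x)$, then $x$ is not removed from anything at the scales in $[i,\tau(x)]$.
So $x\in V_i$, and either $x\in W_i$ or there is no stop in $[i,\tau(x)]$.
In the latter case $\|w_{\tau(x)}(x)-w_i(x)\|\le2\epsilon$.
Thus, whether or not $i<\tau(x)$,
\[
\ip{z(x)}{w_{\tau(x)}(x)}^2\le8\epsilon^2+2\ip{z_i(x)}{w_i(x)}^2+1_{V_i\cap W_i}(x).
\]
Here $i\in\{j(Q),j(Q)+1\}$, and $x$ lies in a ball of radius $O(2^{j(Q)})$ that depends only on $Q$.
Sum over $x$ and apply Proposition~\ref{prop:smoothing} on each of these balls.
With \eqref{eq:lower} and \eqref{eq:packing} this gives
\[
\epsilon^2|E|\lesssim(\theta^\kappa+\eta^{1+\kappa})\sum_{Q\text{ flagged}}2^{j(Q)D}\lesssim(\theta^\kappa\eta\inv+\eta^\kappa)\,U\epsilon^{-2}R^D.
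\]
Choose $\eta=\theta^{\kappa/2}$ and $\epsilon=\theta^{\kappa^2/12}$.
Then $|E|\lesssim U\epsilon^2R^D$, and outside $E$ the alignment is at most $9\epsilon^2$.
\end{proof}

\begin{proposition}\label{prop:alignment}
Let $w$ be a process of depth $k\ge0$ for the weight $2^\ell\alpha$, where $\ell\in\Z$.
Then
\[
\sum_x\max_j\rho^w_j(x)\lesssim2^{Ck-c|\ell|}R^D.
\]
\end{proposition}
\begin{proof}
Suppose first that $\ell\ge0$.
Group the tiles of scale $j$ that meet a given ball of radius $2^j$ according to the pair $(Q,I')$ chosen for them.
There are $O(2^{kd})$ groups.
Within a group, linearity, \eqref{eq:trivial}, the inequality $\Loss_{I'}\le2^{kd}\Loss_{I_Q}$, and Proposition~\ref{prop:weight} give
\[
\Big\|\sum_\sigma\zeta_\sigma w(\sigma)\Big\|^2\le2^{kd}\,\Gram_{2^\ell\alpha,Q}(\zeta)\lesssim2^{kd-\ell/3}\nu_j\sum_\sigma\zeta_\sigma^2.
\]
By duality $\sum_\sigma\ip z{w(\sigma)}^2\lesssim2^{kd-\ell/3}\nu_j\|z\|^2$.
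Since tiles have $2^{jd}$ points, $w_j$ is $O(2^{2kd-\ell/3})$-diffuse at scale $j$.
Now apply Lemma~\ref{lem:process-jumps} and the Maximal Lemma~\ref{lem:maximal}.

Suppose now that $\ell<0$.
By \eqref{eq:resolvent}, and because all profiles are bounded by one,
\begin{equation}\label{eq:small}
\|c^\ell(\phi_\sigma;Q,I')\|^2\le\tr FF^*\lesssim2^\ell\sum_{Q'\in\Dict(Q)}\alpha(Q').
\end{equation}
Let $m(x)$ be the sum of $\alpha(Q')$ over the cells with $\dist(x,Q')\le C2^{j(Q')}$.
If $C$ is large enough, then \eqref{eq:local} shows that $\|w_j(y)\|^2\lesssim2^\ell m(x)$ whenever $\dist(x,y)\le d2^j$.
Hence $\max_j\rho_j^w(x)\lesssim2^\ell m(x)$, while $\sum_xm(x)\lesssim R^D$ by \eqref{eq:mass}.
\end{proof}

\section{Jumps of double averages}\label{sec:jumps}
We can now prove the dyadic form of the main result.
For $1\le k\le j\le J$ let
\[
\Delta_{j,k}(x)^2=\E_{I'}|M_{I'}(x)-M_{I_j(x)}(x)|^2,
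\]
where $I'$ runs over the subcubes of $I_j(x)$ of depth $k$.
\begin{theorem}\label{thm:dyadic}
For all $\epsilon>0$ and $k\ge1$ we have
\[
\sum_x\Jump_\epsilon\big((M_{I_j(x)}(x))_{0\le j<J}\big)\lesssim\epsilon^{-2}R^D,
\qquad
\sum_x\sum_{j=k}^J\Delta_{j,k}(x)^2\lesssim k^3R^D.
\]
\end{theorem}
We deduce this from two estimates for the individual terms in Lemma~\ref{lem:expansion}.
Fix $\ell\in\Z$.
Let $v$ be the basic $a$-process for the weight $2^\ell\alpha$, let $w$ be the basic $b$-process for the weight $2^{\ell+1}\alpha$, and put
\[
\pi_j^\ell(x)=\ip{v_j(x)}{w_j(x)}.
\]
We will use that for a $b$-tile $\tau$ of scale $j\le J$
\begin{equation}\label{eq:parent}
\E_{x\in\tau}\ip z{v_{j+1}(x)}^2\le2^d\rho^v(\hat\tau)\|z\|^2,
\end{equation}
and that $\tau\mapsto\rho^v(\hat\tau)$ is adapted to the $b$-tiles.

\begin{proposition}\label{prop:jumps}
For every $\epsilon>0$ we have $\epsilon^2\sum_x\Jump_\epsilon(\pi^\ell(x))\lesssim2^{-c|\ell|}R^D$.
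\end{proposition}
\begin{proof}
By Proposition~\ref{prop:alignment} there is $\eta=2^{-c|\ell|}$ such that
\[
\sum_x\big(\max_j\rho_j^w+\max_j\rho_j^v\big)\lesssim\eta R^D.
\]
Let $\delta=\epsilon/10$, let $\bar v,\bar w$ be the $\delta$-skeletons, and put $\bar\pi_j=\ip{\bar v_j}{\bar w_j}$.
Then $|\pi_j^\ell-\bar\pi_j|\le2\delta$, so $\Jump_\epsilon(\pi^\ell)\le\Jump_{6\delta}(\bar\pi)$.
The sequence $\bar\pi$ starts at $\bar\pi_{J+1}=0$ and changes only at \emph{stops}, by which we mean stops of $v$ or of $w$.
By Lemmas \ref{lem:least-squares} and \ref{lem:energy} the sequences
\[
\gamma_j^v=\|\bar v_j-\bar v_{j+1}\|^2,\qquad\gamma_j^w=\|\bar w_j-\bar w_{j+1}\|^2
\]
are $5$-Carleson for their respective tiles.
They are supported in $\Omega$ and exceed $\delta^2$ at the respective stops.
In particular, the total number of stops over all $x$ is $O(\epsilon^{-2}R^D)$.
We estimate the jumps in two ways.

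Each jump of $\bar\pi$ of size greater than $6\delta$ has an endpoint at which $|\bar\pi|>3\delta$.
The same value is taken at the most recent stop $i$, and there $|\pi_i^\ell|>\delta$.
Each stop arises in this way from at most two jumps.
On an $a$-tile $\sigma$ of scale $i$ we have $\E_\sigma(\pi_i^\ell)^2\le\rho^w(\sigma)$, and symmetrically on $b$-tiles.
Hence \eqref{eq:carleson} gives
\begin{equation}\label{eq:large}
\delta^2\sum_x\Jump_{6\delta}(\bar\pi)\le2\delta^{-2}\sum_x\sum_i(\gamma_i^v\rho_i^w+\gamma_i^w\rho_i^v)\lesssim\epsilon^{-2}\eta R^D.
\end{equation}

For the second estimate write
\[
\bar\pi_j-\bar\pi_{j+1}=\ip{\bar v_j-\bar v_{j+1}}{\bar w_j}+\ip{\bar v_{j+1}}{\bar w_j-\bar w_{j+1}}.
\]
The mean square of the first term on an $a$-tile $\sigma$ of scale $j$ is at most $2\gamma^v(\sigma)(\rho^w(\sigma)+\delta^2)$.
By \eqref{eq:parent}, the mean square of the second term on a $b$-tile $\tau$ of scale $j$ is at most $2\gamma^w(\tau)(2^d\rho^v(\hat\tau)+\delta^2)$.
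So \eqref{eq:carleson} gives
\[
\sum_x\sum_j|\bar\pi_j-\bar\pi_{j+1}|^2\lesssim(\eta+\epsilon^2)R^D.
\]
Let $L>0$.
The number of jumps that span more than $L$ stops is at most the number of stops divided by $L$.
By the Cauchy--Schwarz inequality, each of the other jumps contributes at least $(6\delta)^2/L$ to the last sum.
With $L=(\eta+\epsilon^2)^{-1/2}$ we obtain
\begin{equation}\label{eq:smalleps}
\epsilon^2\sum_x\Jump_{6\delta}(\bar\pi)\lesssim\big(L\inv+L(\eta+\epsilon^2)\big)R^D\lesssim(\eta^{1/2}+\epsilon)R^D.
\end{equation}
Use \eqref{eq:large} if $\epsilon\ge\eta^{1/3}$ and \eqref{eq:smalleps} otherwise.
\end{proof}

With $\sigma$, $\tau$, and $Q$ as in Lemma~\ref{lem:expansion}, let
\[
\pi_{j,I}^\ell(x)=\ip{c^\ell(\phi_\sigma;Q,I)}{c^{\ell+1}(\phi_\tau;Q,I)}.
\]
\begin{proposition}\label{prop:square}
For $k\ge1$, with $I'$ running over the subcubes of $I_j(x)$ of depth $k$, we have
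\[
\sum_x\sum_{j=k}^J\E_{I'}|\pi_{j,I'}^\ell(x)-\pi_{j+1}^\ell(x)|^2\lesssim\min\big(k,2^{Ck-c|\ell|}\big)R^D.
\]
\end{proposition}
\begin{proof}
Write $\pi_{j,I'}^\ell(x)-\pi_{j+1}^\ell(x)$ as
\begin{equation}\label{eq:split}
\ip{c^\ell(\phi_\sigma;Q,I')-v(\hat\sigma)}{c^{\ell+1}(\phi_\tau;Q,I')}
+\ip{v_{j+1}(x)}{c^{\ell+1}(\phi_\tau;Q,I')-w(\hat\tau)}.
\end{equation}
All coefficient vectors lie in the unit ball, so the bound $O(kR^D)$ follows from parts \eqref{it:carl} and \eqref{it:sub} of Lemma~\ref{lem:energy}.

For the other bound choose a family of $O(2^{kd})$ $b$-processes $w'$ of depth $k$, for the weight $2^{\ell+1}\alpha$, such that for every $b$-tile of scale between $k$ and $J$ every possible pair $(Q,I')$ is used by one of them.
Fix an $a$-tile $\sigma$.
As $x$ runs over $\sigma$, the cell $Q$ takes $O(1)$ values.
By Lemma~\ref{lem:energy}\eqref{it:sub}, the mean square of the first term in \eqref{eq:split} over $x\in\sigma$ and over $I'$ is therefore
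\[
\lesssim\gamma^k(\sigma)\sum_{w'}\rho^{w'}(\sigma).
\]
Similarly, by \eqref{eq:parent}, the mean square of the second term over $x\in\tau$ and over $I'$ is $O(\gamma^k(\tau)\rho^v(\hat\tau))$.
Here $\gamma^k$ refers to $v$ on $a$-tiles and to $w$ on $b$-tiles.
We conclude by \eqref{eq:carleson}, Lemma~\ref{lem:energy}\eqref{it:carl}, and Proposition~\ref{prop:alignment}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyadic}]
Put $\Pi_j=2^{-1/2}\sum_{\ell\in\Z}\pi_j^\ell$.
The series converges absolutely at each point, by \eqref{eq:small} as $\ell\to-\infty$ and by \eqref{eq:trivial} and Proposition~\ref{prop:weight} as $\ell\to\infty$.
Apply \eqref{eq:subadd} with $\epsilon_\ell=\epsilon/(4+4\ell^2)$ and use Proposition~\ref{prop:jumps}.
This gives
\[
\sum_x\Jump_\epsilon(\Pi(x))\lesssim\epsilon^{-2}R^D\sum_\ell(1+\ell^2)^22^{-c|\ell|}\lesssim\epsilon^{-2}R^D.
\]
By Lemma~\ref{lem:expansion}, Proposition~\ref{prop:square}, and Minkowski's inequality,
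\begin{equation}\label{eq:compare}
\sum_x\sum_{j=k}^J\E_{I'}|M_{I'}(x)-\Pi_{j+1}(x)|^2\lesssim\Big(\sum_\ell\min\big(k,2^{Ck-c|\ell|}\big)^{1/2}\Big)^2R^D\lesssim k^3R^D.
\end{equation}
Since $M_{I_j(x)}(x)$ is the mean of the numbers $M_{I'}(x)$, replacing $\Pi_{j+1}(x)$ by it can only decrease the left-hand side.
This is the second claim.
The cube $I_{j-1}(x)$ has depth $1$ in $I_j(x)$, so \eqref{eq:compare} also gives
\[
\sum_x\sum_{j=1}^J|M_{I_{j-1}(x)}(x)-\Pi_{j+1}(x)|^2\lesssim R^D.
\]
The first claim now follows from \eqref{eq:subadd}.
\end{proof}

It remains to pass from dyadic cubes to the cubes $\{0,\dots,N-1\}^d$, and from $\Gamma$ to $X$.
For this we use a random dyadic grid, the Rademacher--Menshov decomposition, and Calder\'on's transference principle \cite{Cal68}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first stay on $\Gamma$.
Let $K_N=\{0,\dots,N-1\}^d$ and $A_N(x)=\E_{n\in K_N}f(a^nx)g(b^nx)$.
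We claim that
\begin{equation}\label{eq:group}
\sum_x\Jump_\epsilon\big((A_N(x))_{N\le2^{J-1}}\big)\lesssim\epsilon^{-2}R^D.
\end{equation}
Choose $\beta$ uniformly at random in $\{0,\dots,2^J-1\}^d$.
Fix $x$, and abbreviate $M_j=M_{I_j(x)}(x)$.
For $1\le j\le J$ consider the block of integers $N\in(2^{j-2},2^{j-1}]$, and let $e_j$ be the supremum of $|A_N-M_{j-1}|$ on this block plus the $2$-variation of $A_N$ on this block.
Applying \eqref{eq:subadd} and distinguishing jumps within a block from jumps between blocks, we get for every $\beta$
\begin{equation}\label{eq:long-short}
\Jump_\epsilon\big((A_N)_{N\le2^{J-1}}\big)\le\Jump_{\epsilon/2}\big((M_j)_{0\le j<J}\big)+C\epsilon^{-2}\sum_{j=1}^Je_j^2.
\end{equation}

Let $E_j$ be the event that $I_{j-1}(x)$ and $I_j(x)$ have the same lowest corner.
On this event $u(x)+K_N\subset I_j(x)$ for all $N\le2^{j-1}$.
Consider
\[
H(N)=2^{-jd}\sum_{n\in K_N}\big(f(a^nx)g(b^nx)-M_j\big),\qquad0\le N\le2^{j-1}.
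\]
The increments of $H$ along an increasing sequence are sums over disjoint shells $u(x)+(K_{N'}\setminus K_N)$.
Decompose each shell into maximal cubes of our grid.
It contains $O(2^{k(d-1)})$ maximal cubes of depth $k$, because the parent of each of them straddles the boundary of the shell.
A cube $I'$ of depth $k$ contributes $2^{-kd}(M_{I'}(x)-M_j)$.
By the Minkowski and Cauchy--Schwarz inequalities,
\[
V^2(H)\lesssim\sum_{k=1}^j\big(2^{k(d-1)}\cdot2^{-2kd}\cdot2^{kd}\Delta_{j,k}^2\big)^{1/2}=\sum_{k=1}^j2^{-k/2}\Delta_{j,k}=:\Delta_j.
\]
We have $H(0)=0$ and $A_N-M_j=(2^j/N)^dH(N)$, where the first factor is monotone and at most $4^d$ on the block.
Moreover $|M_j-M_{j-1}|\le2^{d/2}\Delta_{j,1}$.
Hence $e_j\lesssim\Delta_j$ on $E_j$.

The quantity $e_j$ depends on $\beta$ only through $I_{j-1}(x)$, whereas $E_j$ has probability $2^{-d}$ and is independent of $I_{j-1}(x)$.
Therefore
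\[
\E_\beta\,e_j^2=\E_\beta(e_j^2\mid E_j)\lesssim\E_\beta\Delta_j^2.
\]
Theorem~\ref{thm:dyadic} gives $\sum_x\sum_j\Delta_j^2\lesssim R^D$ for every $\beta$.
Averaging \eqref{eq:long-short} over $\beta$, summing over $x$, and using Theorem~\ref{thm:dyadic} once more proves \eqref{eq:group}.

Now let $f,g\in L^\infty(X)$.
By scaling and \eqref{eq:subadd} we may assume that they are real and bounded by one.
The countable group $\Gamma$ acts on a conull subset of $X$, with $a^n$ acting as $T^n$ and $b^n$ as $S^n$.
Let $R=d2^J$.
For $\xi\in X$ apply \eqref{eq:group} to the restrictions of $x\mapsto f(x\xi)$ and $x\mapsto g(x\xi)$ to $B(1,R)$.
For $x\in B(1,R/2)$ and $N\le2^{J-1}$ we have $A_N(x)=A_N(f,g)(x\xi)$.
Integrating in $\xi$ and using the invariance of $\mu$, we obtain
\[
|B(1,R/2)|\int_X\Jump_\epsilon\big((A_N(f,g))_{N\le2^{J-1}}\big)\,\dif\mu\lesssim\epsilon^{-2}R^D.
\]
Divide by $|B(1,R/2)|\gtrsim R^D$ and let $J\to\infty$.
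\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A sequence $y$ bounded by one satisfies
\[
V^r(y)^r\le\sum_{m\ge0}2^{r(1-m)}\Jump_{2^{-m}}(y).
\]
For $r>2$ this and Theorem~\ref{thm:main} give the variational estimate, and hence almost everywhere convergence for bounded functions.
For unbounded functions we may assume that $1/p+1/q=1$.
If $1<p,q<\infty$, then H\"older's inequality gives
\[
\sup_N|A_N(f,g)|\le\big(\sup_NA_N(|f|^p,1)\big)^{1/p}\big(\sup_NA_N(1,|g|^q)\big)^{1/q}.
\]
If one exponent is infinite, the corresponding factor is replaced by the $L^\infty$ norm.
By the maximal ergodic theorem for $\Z^d$-actions, the error made by truncating $f$ and $g$ at a large height therefore tends to zero in measure, uniformly in $N$.
\end{proof}

\begin{thebibliography}{KMPWW}

\bibitem[Bas72]{Bas72}
H.~Bass, \emph{The degree of polynomial growth of finitely generated nilpotent groups}, Proc. London Math. Soc. (3) \textbf{25} (1972), 603--614.

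\bibitem[BD26]{BD26}
L.~Becker and P.~Durcik, \emph{The shifted bilinear Hilbert transform}, arXiv:2603.20173.

\bibitem[BL02]{BL02}
V.~Bergelson and A.~Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. \textbf{147} (2002), 429--470.

\bibitem[BL04]{BL04}
V.~Bergelson and A.~Leibman, \emph{Failure of the Roth theorem for solvable groups of exponential growth}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 45--53.

\bibitem[Bou89]{Bou89}
J.~Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{69} (1989), 5--45.

\bibitem[Bou90]{Bou90}
J.~Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. \textbf{404} (1990), 140--161.

\bibitem[Cal68]{Cal68}
A.~P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{59} (1968), 349--353.

\bibitem[DOP17]{DOP17}
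Y.~Do, R.~Oberlin, and E.~A. Palsson, \emph{Variation-norm and fluctuation estimates for ergodic bilinear averages}, Indiana Univ. Math. J. \textbf{66} (2017), 55--99.

\bibitem[Doo+26]{DDRST26}
F.~van Doorn, P.~Durcik, J.~Roos, L.~Slav\'\i kov\'a, and C.~Thiele, \emph{A blueprint for the formalization of norm-variation of multiple ergodic averages for commuting transformations}, arXiv:2608.27321.

\bibitem[Dur+19]{DKST19}
P.~Durcik, V.~Kova\v c, K.~A. \v Skreb, and C.~Thiele, \emph{Norm variation of ergodic averages with respect to two commuting transformations}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 658--688.

\bibitem[Gui73]{Gui73}
Y.~Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France \textbf{101} (1973), 333--379.

\bibitem[HK70]{HK70}
A.~E. Hoerl and R.~W. Kennard, \emph{Ridge regression: biased estimation for nonorthogonal problems}, Technometrics \textbf{12} (1970), 55--67.

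\bibitem[Ion+23]{IMMS23}
A.~D. Ionescu, \'A.~Magyar, M.~Mirek, and T.~Z. Szarek, \emph{Polynomial averages and pointwise ergodic theorems on nilpotent groups}, Invent. Math. \textbf{231} (2023), 1023--1140.

\bibitem[Jon+98]{JKRW98}
R.~L. Jones, R.~Kaufman, J.~M. Rosenblatt, and M.~Wierdl, \emph{Oscillation in ergodic theory}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 889--935.

\bibitem[JW04]{JW04}
R.~L. Jones and G.~Wang, \emph{Variation inequalities for the Fej\'er and Poisson kernels}, Trans. Amer. Math. Soc. \textbf{356} (2004), 4493--4518.

\bibitem[KMT22]{KMT22}
B.~Krause, M.~Mirek, and T.~Tao, \emph{Pointwise ergodic theorems for non-conventional bilinear polynomial averages}, Ann. of Math. (2) \textbf{195} (2022), 997--1109.

\bibitem[Kos+24]{KMPWW}
D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan, and J.~Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.

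\bibitem[Mir26]{Mir26}
M.~Mirek, \emph{The circle method and pointwise ergodic theorems}, arXiv:2602.11344.

\bibitem[Nil26]{Step26b}
\emph{Nilpotent polynomial Radon averages and pointwise ergodic theorems}, announcement, arXiv:2612.30203.

\bibitem[Ope26a]{OAItht}
OpenAI, \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem[Ope26b]{OAImix}
OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem[Poi26]{Step26a}
\emph{Pointwise ergodic theorems on nilpotent groups of arbitrary step}, preprint, arXiv:2612.34171.

\bibitem[Wal12]{Wal12}
M.~N. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. (2) \textbf{175} (2012), 1667--1688.

\bibitem[Zor16]{ZK16}
P.~Zorin-Kranich, \emph{Norm convergence of multiple ergodic averages on amenable groups}, J. Anal. Math. \textbf{130} (2016), 219--241.

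\end{thebibliography}

\end{document}
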